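\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newcommand{\E}{\mathrm{E}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ave}{\operatorname{ave}}
\newcommand{\br}[1]{\langle #1\rangle}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}

\begin{document}

\title{On proper Bayes minimax estimators for\\ non-Gaussian location models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that proper Bayes minimax estimators of a location vector exist in every dimension $p\geq5$, for every error distribution with a nonsingular covariance matrix and a finite third moment. No symmetry, unimodality or smoothness is required. Such estimators were previously known for normal errors, through the theorem of \citet{straw71}, and for certain scale mixtures of normals. First, we construct priors whose square roots are superharmonic potentials, with sources placed according to the error distribution. We then prove that the resulting posterior mean beats the usual estimator at every parameter value. The exponent three is sharp: in each dimension $p\geq3$ there is an error density, with all moments of order below three, under which no proper Bayes rule is minimax. We also consider low dimensions. For bounded scale mixtures of normals with more than two moments, including every multivariate $t$ distribution of finite variance, proper Bayes minimax rules exist if and only if $p\geq5$. Finally, we describe the cases that remain open.
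\end{abstract}

\section{Introduction}

Consider a location model in which we observe
$$
X=\theta+Z, \qquad \theta\in\R^p, \qquad \E(Z)=0, \qquad \operatorname{cov}(Z)=\Sigma ,
$$
where the law of $Z$ is known and $\Sigma$ is nonsingular. Under squared-error loss, $X$ is minimax with constant risk $\tr\Sigma$. An estimator $X+g(X)$ is therefore minimax exactly when
\begin{equation}
\label{riskdiff}
D(\theta)=\E\left\{|g(\theta+Z)|^2+2Z\cdot g(\theta+Z)\right\}\leq0 \quad\mbox{for all }\theta .
\end{equation}
Can the posterior mean under a proper prior satisfy this condition? If so, a coherent Bayesian analysis costs nothing in worst-case risk.

For normal errors the answer is classical. Such priors exist when $p\geq5$ \citep{straw71} and do not when $p\leq4$ \citep{straw72,brown71}. \citet{fsw98} give many further examples, among them Student priors, and \citet{bhagwat26} have recently obtained examples that shrink toward several targets.

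Much less is known for other errors, although the inadmissibility of $X$ is a very general fact \citep{brown66}. Work on scale mixtures of normals began with \citet{straw74}. Within subclasses of that family, \citet{maruyama03} and \citet{fks08} found proper Bayes minimax rules. For general spherical errors, \citet{mt08} identify the absence of a tractable class like Strawderman's as the main obstacle. Their minimaxity results use improper priors, as do those of \citet{fs08} and \citet{fms13}; \citet{bs12} review this literature. Without spherical symmetry there are conditions for minimaxity outside a compact set \citep{berger76}, and risk bounds for non-Bayesian rules of James--Stein type \citep{fathi22}. We know of no earlier existence theorem for proper Bayes minimax rules beyond normal scale mixtures, and no non-existence theorem beyond the normal.

The difficulty is that a proper prior must have fairly light tails, and these can be much lighter than those of the error in some directions. An observation in such a direction is then read as an outlier, and the posterior mean moves it a long way. When $\theta$ really does lie there, the loss is large. The prior has to anticipate every such direction while keeping its total mass finite.

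This paper has three aims. First, we show that this can always be done when $p\geq5$ and $\E|Z|^3<\infty$ (Proposition \ref{main}). For normal scale mixtures, and for samples of any size from a density with all moments finite, an ordinary Student prior is enough (Proposition \ref{student}). Second, we show that no lower moment will do (Proposition \ref{third}). The counterexamples can be as simple as two normal coordinates together with a multivariate Pareto vector. Third, we prove that five dimensions are necessary for a broad class of normal scale mixtures, with no restriction on the prior (Proposition \ref{four}).

Taken together, these results show that the existence half of the normal theory depends on the error distribution only through a moment condition, and they identify its exact order.

\section{Squared-potential priors and their construction}
\label{sec:priors}

Under a prior density $\pi$, the posterior mean is $X+g(X)$ with
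\begin{equation}
\label{bayesrule}
g(x)=-\frac{\E\{Z\pi(x-Z)\}}{m(x)},\qquad m(x)=\E\,\pi(x-Z).
\end{equation}
For standard normal errors this rule is minimax when $\sqrt m$ is superharmonic \citep{stein81}. For other errors, a formal Taylor expansion of the kind used by \citet{brown79} gives
\begin{equation}
\label{heuristic}
D(\theta)\approx \frac{4L\psi(\theta)}{\psi(\theta)},\qquad \psi=\sqrt\pi,\qquad L=\tr(\Sigma^2\nabla^2),
\end{equation}
when $\pi$ is very diffuse. Here $\nabla^j$ denotes the array of derivatives of order $j$. The approximation can fail badly under heavy tails, so we build a prior for which it can be proved.

Let $p\geq5$, and write
$$
\br x=(1+|\Sigma^{-1}x|^2)^{1/2},\qquad k_j(x)=\br x^{\,2-p-j}.
$$
Direct differentiation gives $-Lk_0=p(p-2)k_4$ and $|\nabla^jk_0|\leq Ck_j$. Throughout, $C$ and $c$ are positive constants that may change from line to line. For a nonzero measure $\nu$, put $\tilde\nu(\dd x)=\br x\,\nu(\dd x)$ and define
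\begin{equation}
\label{potentials}
\begin{aligned}
\psi&=k_0*\nu, &\qquad F&=k_1*\tilde\nu+k_0*\nu,\\
S&=-\psi L\psi, & H&=k_3*\tilde\nu+k_2*\nu .
\end{aligned}
\end{equation}
Our priors are rescaled versions of $\psi^2$. The function $S$ measures the reduction in risk predicted by (\ref{heuristic}), while $F$ and $H$ bound the derivatives of $\psi$. Indeed, since $\br x\leq\br y+\br{x-y}$,
\begin{equation}
\label{derivs}
\begin{gathered}
\psi+\br x|\nabla\psi|+\br x|\nabla^2\psi|\leq CF,\qquad \br x|\nabla^3\psi|\leq CH,\\
|\nabla\psi|\leq C\psi,\qquad 0<S\leq C\psi^2 .
\end{gathered}
\end{equation}

The error in (\ref{heuristic}) involves averages of $F^2$ and $H$ over the points that the noise can reach. The following lemma says that $\nu$ can be chosen to make $S$ dominate any prescribed average of this kind.

\begin{lemma}
\label{prior}
Let $p\geq5$, and let $\kappa$ be any probability measure on $\R^p$. There is a nonzero measure $\nu$ on $\mathbb Z^p$ such that the functions in (\ref{potentials}) are finite, $\int\psi^2<\infty$, and
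\begin{equation}
\label{absorb}
(\kappa*F^2)(x)+\br x\,\psi(x)\,(\kappa*H)(x)\leq C\br x^2S(x)\quad\mbox{for all }x .
\end{equation}
The constant $C$ depends only on $p$ and $\Sigma$.
\end{lemma}

\begin{proof}
See Appendix \ref{app:prior}.
\end{proof}

The construction adds a source wherever (\ref{absorb}) would otherwise fail. Each new source enlarges the left side somewhere else, and so we are led to a fixed-point problem. The dimension enters through the square-integrability of $k_0$, which holds exactly when $p\geq5$.

\section{Minimaxity in five or more dimensions}

Our main result combines these priors with a bound on the error in (\ref{heuristic}).

\begin{proposition}
\label{main}
Suppose that $p\geq5$ and $\E|Z|^3<\infty$. Then there is a smooth, positive, proper prior density whose posterior mean (\ref{bayesrule}) has risk strictly less than $\tr\Sigma$ at every $\theta$. This estimator is minimax. If $Z$ has a density, it is also admissible.
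\end{proposition}

\begin{proof}
See Appendix \ref{app:main}.
\end{proof}

The errors in Proposition \ref{main} may be skewed, multimodal, bounded or discrete, and their coordinates may be dependent in any way. Independent Laplace, logistic, centered exponential or $t_4$ coordinates are all covered. So is every positive-definite quadratic loss, since the hypotheses survive a linear change of variables.

The prior has the form $\pi(\theta)\propto\psi(h\theta)^2$, where $h$ is below a threshold depending only on $p$, $\Sigma$ and $\E|Z|^3$. The function $\psi$ depends on the whole error distribution, however, and has no closed form. In two common situations it can be replaced by something familiar. For a positive-definite matrix $\Gamma$, consider the Student prior
\begin{equation}
\label{tprior}
\pi(\theta)\propto\left(1+h^2|\Gamma^{-1}\theta|^2\right)^{-(p+\alpha)/2},\qquad 0<\alpha<p-4 .
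\end{equation}
By a normal scale mixture we mean a law with $(Z\mid V)\sim\N(0,VI)$ for some random $V>0$.

\begin{proposition}
\label{student}
Let $p\geq5$. In each of the following cases the conclusion holds for all sufficiently small $h>0$.
\begin{enumerate}
\item[(a)] Suppose that $Z$ is a normal scale mixture with $\E V^{1+\alpha/2}<\infty$, and take $\Gamma=I$. Then the posterior mean under (\ref{tprior}) has smaller risk than $X$ at every $\theta$.
\item[(b)] Suppose that $Y_1,\ldots,Y_n$ is a random sample from a location family having a density with finite moments of all orders. Let $A=(Y_2-Y_1,\ldots,Y_n-Y_1)$, let $\Sigma_A=\operatorname{cov}(\bar Y\mid A)$, and take $\Gamma=(\E\,\Sigma_A^2)^{1/2}$. Then the posterior mean under (\ref{tprior}), given the whole sample, has smaller risk than Pitman's estimator at every $\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
See Appendix \ref{app:student}.
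\end{proof}

Pitman's estimator is minimax, so both parts yield proper Bayes minimax rules. Part (b) is a uniform version of the expansions in \citet{berger76} and \citet{brown79}. The device of weakening the shrinkage by enlarging a scale is also well established; see \citet{brown66} and, for proper priors under normal errors, \citet{bhagwat26}.

\section{Obstructions from heavy tails and low dimension}

We now turn to cases where no proper prior works. The priors in this section are arbitrary probability measures. Both results rest on a limit to how far a minimax rule can move the data.

\begin{lemma}
\label{energy}
If $X+g(X)$ is minimax, then for all $x_0\in\R^p$ and $R\geq1$,
$$
\int_{|x-x_0|\leq R}|g(x)|^2\,\dd x\leq CR^{p-2},
$$
where $C$ depends only on the law of $Z$.
\end{lemma}

\begin{proof}
See Appendix \ref{app:third}.
\end{proof}

The decision problem makes sense as soon as $Z$ has a variance, and one might expect Proposition \ref{main} to hold under that assumption alone. It does not.

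\begin{proposition}
\label{third}
Let $p\geq3$ and $Z=(G,\,W-\E W)$, where $G\sim\N(0,I_2)$ and $W$ is an independent random vector in $(0,\infty)^{p-2}$ with finite variance. Suppose that $W$ has a density satisfying
\begin{equation}
\label{tail}
q(w)\geq c\,|w|^{-p-1}\exp\{(\log|w|)^{2/3}\}
\end{equation}
for all sufficiently large $|w|$ in this orthant. Then no proper Bayes estimator is minimax.
\end{proposition}

\begin{proof}
See Appendix \ref{app:third}.
\end{proof}

If equality holds in (\ref{tail}) for large $|w|$, then $\E|Z|^\gamma<\infty$ for every $\gamma<3$. Thus the exponent in Proposition \ref{main} cannot be lowered in any dimension. The condition also holds for the Pareto densities $q(w)\propto(1+\sum_iw_i)^{-(p-2+\gamma)}$ with $2<\gamma<3$.

The proof shows where the third moment comes from. To keep outliers from being moved too far, the marginal density must typically be at least of order $|w|q(w)$ near the subspace that carries $W$. This subspace has codimension two, and by Lemma \ref{energy} the marginal can decay only very slowly in the two remaining directions. Its integral then diverges.

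Our last result concerns the dimension.

\begin{proposition}
\label{four}
Suppose that $Z$ is a normal scale mixture with a bounded density, and that $\E V^{1+\varepsilon}<\infty$ for some $\varepsilon>0$. Then a proper Bayes minimax estimator exists if and only if $p\geq5$.
\end{proposition}

\begin{proof}
See Appendix \ref{app:four}.
\end{proof}

In particular, this decides the question for the multivariate $t$ distribution in every dimension and for all degrees of freedom greater than two. The delicate case is $p=4$. Roughly speaking, minimaxity allows the marginal to decay like $|x|^{4-2p}$, which in four dimensions misses integrability by only a logarithm. The errors in the argument must therefore be summable over dyadic scales.

\section{Discussion}

In five or more dimensions, three finite moments guarantee that a proper Bayes estimator can be minimax, and no smaller number does. Normal scale mixtures behave better than the worst case, since anything more than two moments is enough for them.

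Our results leave several issues open. The main one is low dimension, where we have not classified all error distributions. Some hypothesis is needed in Proposition \ref{four}. For example, let $Z$ be uniform on the unit sphere in $\R^4$, and take the James--Stein rule $X-X/|X|^2$, whose minimaxity is a boundary case of \citet{brandwein79}. Its loss is exactly $|\theta|^2/|X|^2$, so by Newton's theorem its risk is $\min(|\theta|^2,1)$. It is therefore a Bayes rule, though not the only one, for a point mass at the origin. We do not know whether an everywhere positive error density can admit a proper Bayes minimax rule when $p$ is three or four.

A second issue concerns samples of size $n>1$. Proposition \ref{student}(b) assumes all moments, and we have not found the sharp condition in that setting. Finally, our threshold for $h$ is not numerically explicit, and the guaranteed improvement in risk may be small. It would be useful to know how concentrated a minimax prior can be for a given error distribution.

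\appendix

\section{Details for constructing the prior}
\label{app:prior}

Here we prove Lemma \ref{prior}. All constants depend only on $p$ and $\Sigma$. Call a positive function $A$ \emph{log-Lipschitz} if $A(x)\leq e^{C|x-y|}A(y)$ for all $x,y$. Each $k_j$ has this property. It is preserved by sums, products, fixed powers, and convolution with a positive measure.

We use the elementary estimates
$$
\br\cdot^{-a}*\br\cdot^{-b}\asymp
\begin{cases}
\br\cdot^{\,p-a-b} & \mbox{if } a,b<p<a+b,\\
\br\cdot^{-a} & \mbox{if } 0<a<p<b,
\end{cases}
$$
which follow by splitting the integral at $x$ into the regions $|y|\leq|x|/2$, $|y-x|\leq|x|/2$, and the rest. As $p\geq5$ and $k_2\leq k_1$, they give
\begin{equation}
\label{conv}
k_1*k_1\asymp k_0,\quad k_1*k_0\asymp k_{-1},\quad k_0*k_0\asymp k_{-2},\quad k_1*k_3\leq Ck_1,\quad k_1*k_2\leq Ck_0 .
\end{equation}

\paragraph{An integral bound.} Suppose first that $\nu$ has finite support. Let $B$ be the left side of (\ref{absorb}), and put
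$$
\mathcal E=\int\br x^2\psi\,\dd\nu=\frac12\iint\left(\br x^2+\br y^2\right)k_0(x-y)\,\nu(\dd x)\nu(\dd y).
$$
By (\ref{conv}),
\begin{equation}
\label{Fnorm}
\|\psi\|_2^2\leq\|F\|_2^2\leq C\iint\left(\br x\br y+\br{x-y}^2\right)k_0(x-y)\,\nu(\dd x)\nu(\dd y)\leq C\mathcal E .
\end{equation}
The same estimates show that $\br\cdot\psi\leq k_0*\tilde\nu+k_{-1}*\nu\leq Ck_1*F$ and that $k_1*H\leq CF$. Since $k_1$ is even,
$$
\int\br\cdot\psi\,(\kappa*H)\leq C\int F\,(\kappa*k_1*H)\leq C\int F\,(\kappa*F)\leq C\|F\|_2^2 .
$$
Also $\int\kappa*F^2=\|F\|_2^2$. Because $B$ is log-Lipschitz, there is a constant $C_1$ such that
\begin{equation}
\label{Bsum}
\sum_{j\in\mathbb Z^p}B(j)\leq C\int B\leq C_1\mathcal E .
\end{equation}

\paragraph{A fixed point.} We follow the a priori bound method of \citet{schaefer55}. Fix $n$. For a nonnegative vector $a=(a_j)$ indexed by $\{j\in\mathbb Z^p:|j|\leq n\}$, take $\nu=\delta_0+\sum_ja_j\delta_j$ and define the continuous map
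$$
T(a)_j=\frac{B(j)}{2C_1\br j^2\psi(j)} .
$$
If $a=\lambda T(a)$ with $0\leq\lambda\leq1$, then (\ref{Bsum}) gives $\mathcal E\leq\psi(0)+\mathcal E/2$. Moreover $\psi(0)\leq C\|\psi\|_2\leq C\sqrt{\mathcal E}$, by the log-Lipschitz property and (\ref{Fnorm}). Hence $\mathcal E\leq C_2$, with $C_2$ independent of $n$, $\lambda$ and $\kappa$. As $k_0(0)=1$, we also have $|a|^2\leq\mathcal E\leq C_2$.

Choose $r>\sqrt{C_2}$, and apply Brouwer's theorem to $T(a)/\max\{1,|T(a)|/r\}$ on the set $\{a\geq0:|a|\leq r\}$. A fixed point has the form $a=\lambda T(a)$, so $|a|<r$. This forces $\lambda=1$. Call the resulting measure $\nu_n$.

\paragraph{The limit.} Along a subsequence every coefficient $a_j$ converges, defining a measure $\nu\geq\delta_0$. By Fatou's lemma, $F\leq\liminf F_n$ and $H\leq\liminf H_n$. Thus $F$ is square-integrable by (\ref{Fnorm}), and so is finite everywhere. The same holds for $\psi\leq F$ and $H\leq F$.

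Let $\psi_n^R$ be the contribution to $\psi_n$ from sources with $|j|>R$. Its values on $\{|x|\leq R/2\}$ agree up to a constant factor, so there $\psi_n^R\leq CR^{-p/2}\|\psi_n\|_2\leq CR^{-p/2}$. It follows that $\psi_n\to\psi$ pointwise. A further application of Fatou's lemma now yields
$$
a_j\geq \frac{B(j)}{2C_1\br j^2\psi(j)}\quad\mbox{for all }j\in\mathbb Z^p .
$$
If $j$ is a lattice point nearest to $x$, then $-L\psi(x)\geq p(p-2)k_4(x-j)a_j\geq ca_j$. Since $B$, $\psi$ and $\br\cdot$ are log-Lipschitz, $\br x^2S(x)\geq cB(x)$. \qed

\section{Proof of Proposition \ref{main}}
\label{app:main}

Multiply the data and the parameter by $h\in(0,1]$. The error becomes $U=hZ$, and it suffices to find a suitable prior $\psi^2$ in this rescaled problem. We keep $\br\cdot$ and $L$ as defined in Section \ref{sec:priors}. All constants, including those implied by $O(\cdot)$, depend only on $p$, $\Sigma$ and $\E|Z|^3$. Put $t=1+|Z|$, so that $|U|\leq ht$ and $1+|U|\leq t$.

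\paragraph{Choice of prior.} For a nonnegative function $A$, define
$$
\Lambda_uA(x)=A(x)+A(x+u)+A(x-u)+\int_{-1}^1A(x+su)\,\dd s,\qquad \Lambda A=\E(t^3\Lambda_UA).
$$
Then $A\leq\Lambda_uA$, $A\leq\Lambda A$, and $(\Lambda_uA)^2\leq5\Lambda_uA^2$. The operator $\Lambda$ is convolution with a measure of mass $5\E t^3$, which is finite and free of $h$. Apply Lemma \ref{prior} with $\kappa$ equal to the normalized kernel of $\Lambda^2=\Lambda\circ\Lambda$. This gives a smooth, positive, bounded, square-integrable $\psi$ with
\begin{equation}
\label{key}
\br x^{-2}\Lambda^2F^2+\br x^{-1}\psi\,\Lambda^2H\leq CS .
\end{equation}
We shall show that, for small $h$,
\begin{equation}
\label{goal}
\psi(\theta)^2D(\theta)=-4h^4S(\theta)+O\{h^5S(\theta)\}.
\end{equation}

\paragraph{The posterior mean.} For $A=\psi$ or $\nabla\psi$, (\ref{derivs}) shows that both $A$ and the gradient of $\br\cdot A$ are $O(F)$. Write
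$$
\br x\{A(x\pm u)-A(x)\}=\{\br{x\pm u}A(x\pm u)-\br xA(x)\}+(\br x-\br{x\pm u})A(x\pm u).
$$
It follows that
\begin{equation}
\label{diff}
|A(x\pm u)-A(x)|\leq C|u|\br x^{-1}\Lambda_uF(x).
\end{equation}
Let $J=\br\cdot^{-1}(\Lambda F^2)^{1/2}$. This function is log-Lipschitz, and $J^2\leq CS\leq C\psi^2$ by (\ref{key}). Set
$$
d(x)=\psi(x-U)-\psi(x),\qquad b(x)=\E\{Ud(x)\}=\E\{U\psi(x-U)\}.
$$
By (\ref{diff}), $\E\{t(d^2+|\nabla d|^2)\}\leq Ch^2J^2$. Since $m=\psi^2+2\psi\,\E d+\E d^2$, the Cauchy--Schwarz inequality gives
$$
|b|+|\nabla b|\leq Ch^2J,\qquad |m-\psi^2|+|\nabla(m-\psi^2)|\leq Ch\psi J\leq Ch\psi^2 .
$$
In particular $m\geq\psi^2/2$ for small $h$. Formula (\ref{bayesrule}) reads $g=-\{2\psi b+\E(Ud^2)\}/m$, or equivalently
\begin{equation}
\label{gform}
\psi^2g=-2\psi b+r,\qquad r=\frac{2\psi b\,(m-\psi^2)-\psi^2\,\E(Ud^2)}{m}.
\end{equation}
Both $\E(Ud^2)$ and its gradient are $O(h^3J^2)$. Using $|\nabla\psi|\leq C\psi$ and $|\nabla m|\leq C\psi^2$, we obtain
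$$
|r|+|\nabla r|\leq Ch^3J^2,\qquad |g|\leq Ch^2 .
$$

\paragraph{The nonlinear terms.} Fix $\theta$, and put
$$
X=\theta+U,\qquad e=\psi(\theta)-\psi(X),\qquad J_*^2=\br\theta^{-2}(\Lambda_U\Lambda F^2)(\theta).
$$
Then $\E(t^3J_*^2)\leq CS(\theta)$ by (\ref{key}). Also $J(\theta)\leq J_*$ and $J(X)\leq C(1+|U|)J_*$, because $\br\theta\leq C(1+|U|)\br X$. We claim that
\begin{align*}
|e|&\leq ChtJ_*, & |b(X)-b(\theta)|&\leq Ch^3tJ_*,\\
|r(X)|/\psi(X)&\leq Ch^3tJ_*, & |r(X)-r(\theta)|&\leq Ch^4t^2J_*^2 .
\end{align*}
The bounds on the left follow from (\ref{diff}) and $J\leq C\psi$. For those on the right, use the gradient bounds when $|U|\leq1$, and bound the two values separately when $|U|>1$.

Now substitute $\psi(\theta)=\psi(X)+e$ and use (\ref{gform}). This gives
$$
\psi(\theta)g(X)=-2b(X)+\frac{r(X)}{\psi(X)}+e\,g(X)=-2b(\theta)+O(h^3tJ_*)
$$
and
\begin{align*}
\psi(\theta)^2g(X)&=-2\psi(\theta)b(X)-2e\,b(X)+r(X)+2e\frac{r(X)}{\psi(X)}+e^2g(X)\\
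&=-2\psi(\theta)b(X)-2e\,b(\theta)+r(\theta)+O(h^4t^2J_*^2).
\end{align*}
Insert these in (\ref{riskdiff}), with $U$ in place of $Z$. The term $U\cdot r(\theta)$ has mean zero, so
\begin{equation}
\label{reduced}
\psi(\theta)^2D(\theta)=-4\psi(\theta)\,\E\{U\cdot b(X)\}+4b(\theta)\cdot\{b(\theta)-\E(eU)\}+O\{h^5S(\theta)\}.
\end{equation}
In the middle term,
$$
b(\theta)-\E(eU)=\E\left[U\{\psi(\theta+U)+\psi(\theta-U)-2\psi(\theta)\}\right].
$$
The second difference is at most $C|U|^2\br\theta^{-1}\Lambda_UF(\theta)$ in absolute value, by Taylor's theorem and (\ref{derivs}) when $|U|\leq1$, and by (\ref{diff}) otherwise. The expectation is thus $O\{h^3J(\theta)\}$, and the middle term of (\ref{reduced}) is $O\{h^5S(\theta)\}$.

\paragraph{The linear term.} Let $U'=hZ'$ be an independent copy of $U$, let $t'=1+|Z'|$, and define
\begin{align*}
Q&=\psi(\theta+U-U')-\psi(\theta+U)-\psi(\theta-U')+\psi(\theta)+U^T\nabla^2\psi(\theta)U'\\
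&=\int_0^1\!\!\int_0^1U^T\{\nabla^2\psi(\theta)-\nabla^2\psi(\theta+sU-s'U')\}U'\,\dd s\,\dd s' .
\end{align*}
Since $U$ and $U'$ are centered with covariance $h^2\Sigma$,
\begin{equation}
\label{linear}
\E\{U\cdot b(X)\}=\E\{(U\cdot U')\psi(\theta+U-U')\}=-h^4L\psi(\theta)+\E\{(U\cdot U')Q\}.
\end{equation}
Let $\rho=\max(|U|,|U'|)$. There are two cases.

If $\br\theta\geq4\|\Sigma^{-1}\|\rho$, then $\br{\theta+w}\geq\br\theta/2$ for $|w|\leq2\rho$. Integrate $\nabla^3\psi$ from $\theta$ to $\theta+sU$, and from there to $\theta+sU-s'U'$. By (\ref{derivs}),
$$
|Q|\leq C|U||U'|\rho\,\br\theta^{-1}\Lambda_U\Lambda_{U'}H(\theta).
$$
Otherwise $\br\theta\leq C\rho$. Say $\rho=|U|$, the other case being symmetric. Grouping the four values of $\psi$ into two differences along $U'$ gives
$$
|Q|\leq C|U'|\Lambda_U\Lambda_{U'}F(\theta)+C|U||U'|\br\theta^{-1}F(\theta)\leq C|U||U'|\rho\,\br\theta^{-2}\Lambda_U\Lambda_{U'}F(\theta).
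$$
As $\psi\leq F\leq\Lambda_U\Lambda_{U'}F$, in both cases we have, at $\theta$,
$$
\psi\,|U||U'||Q|\leq Ch^5t^3t'^3\left\{\br\theta^{-2}\Lambda_U\Lambda_{U'}F^2+\br\theta^{-1}\psi\,\Lambda_U\Lambda_{U'}H\right\}.
$$
By independence and (\ref{key}), the expectation of the right side is $O\{h^5S(\theta)\}$. Together with (\ref{reduced}) and (\ref{linear}), this proves (\ref{goal}).

Since $S>0$, we conclude that $D(\theta)<0$ everywhere once $h$ is small. If $Z$ has a density, then $m>0$ makes the Bayes rule unique up to sets that are null under every $\theta$. Its Bayes risk is finite, and so it is admissible. \qed

\section{Proof of Proposition \ref{student}}
\label{app:student}

Rescale as in Appendix \ref{app:main}, and define $\br x$ with $\Gamma$ in place of $\Sigma$. The prior becomes $\pi\propto\br\cdot^{-\beta}$, where $\beta=p+\alpha<2p-4$. With $u=\log\pi$, direct calculation gives
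$$
D_0:=|\Gamma\nabla u|^2+2\tr(\Gamma^2\nabla^2u)\leq-\beta(2p-4-\beta)\br\cdot^{-2}.
$$
It therefore suffices to prove that, uniformly in $\theta$ as $h\to0$,
\begin{equation}
\label{tgoal}
h^{-4}D(\theta)=D_0(\theta)+o(1)\br\theta^{-2}.
\end{equation}
We repeatedly use $|\nabla^j\pi|\leq C\pi\br\cdot^{-j}$ and $(\br{x-z}/\br x)^{\pm1}\leq C(1+|z|)$.

\paragraph{Part (a).} Without loss of generality $\E V=1$. Let $\phi_v$ be the $\N(0,vI)$ density. We have $\pi=\E\phi_T$, where $T$ is inverse-gamma with shape $\alpha/2$. Also
$$
\Pr(T+v>s)\leq C\{(1+v)/s\}^{\alpha/2},\qquad |\nabla^j\phi_s(x)|\leq Cs^{-(p+j)/2}e^{-|x|^2/(4s)}.
$$
Sum over dyadic ranges of $T+v$ when $|x|\geq1$, and use the boundedness of $\nabla^j\pi$ when $|x|<1$. For $j=0,1,2$ this yields
$$
\sup_x\ \br x^{\beta+j}\,|\nabla^j(\phi_v*\pi-\pi)(x)|\leq C(1+v)^{\alpha/2}.
$$
By the mean value theorem, the left side is $O(\sqrt v)$ as $v\to0$. Dominated convergence now shows that the $j$th derivatives of both $m=\E(\phi_{h^2V}*\pi)$ and $M=\E(V\phi_{h^2V}*\pi)$ equal $\nabla^j\pi+o(1)\pi\br\cdot^{-j}$, uniformly. Since $g=h^2\nabla M/m$,
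$$
h^{-4}|g|^2=|\nabla u|^2+o(1)\br\cdot^{-2},\qquad h^{-2}\operatorname{div}g=\tr\nabla^2u+o(1)\br\cdot^{-2}.
$$
The identity of \citet{stein81}, applied given $V$, gives $D(\theta)=\E|g(X)|^2+2h^2\E\{V\operatorname{div}g(X)\}$. The function $\br\cdot^{-2}$ is superharmonic, so $\phi_v*\br\cdot^{-2}\leq\br\cdot^{-2}$. This controls the $o(1)$ terms. It also shows, for $A=|\nabla u|^2$ or $\tr\nabla^2u$, that $\sup_x\br x^2|\phi_v*A-A|$ is bounded in $v$. That supremum tends to zero with $v$, because $|\nabla A|\leq C\br\cdot^{-3}$. A second use of dominated convergence proves (\ref{tgoal}).

\paragraph{Part (b).} Pitman's estimator is $X=\bar Y-\E_{\theta=0}(\bar Y\mid A)$. The pair $(X,A)$ determines the sample. The error $Z=X-\theta$ has all moments, and given $A$ it has mean zero and positive-definite covariance $\Sigma_A$. The posterior mean is given by (\ref{bayesrule}), with expectations conditional on $A$, and (\ref{riskdiff}) is its risk minus that of $X$.

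Keep the notation $U=hZ$ and $t=1+|Z|$. Let $w$ denote a function of $A$, free of $h$ and $x$, that has all moments and may change from line to line. Jensen's inequality gives $m/\pi\geq c\,\E(t^{-\beta}\mid A)\geq1/w$. For $j=0,1$, Taylor's theorem gives
$$
\nabla^j(m/\pi-1)=O(hw\br x^{-1-j}),\qquad \nabla^j(gm/\pi-h^2\Sigma_A\nabla u)=O(h^3w\br x^{-2-j}).
$$
Hence $\nabla^j(g-h^2\Sigma_A\nabla u)=O(h^3w\br x^{-2-j})$, and therefore
\begin{align*}
g(\theta+U)&=h^2\Sigma_A\nabla u(\theta)+O(h^3wt^3\br\theta^{-2}),\\
g(\theta+U)-g(\theta)&=h^2\Sigma_A\nabla^2u(\theta)U+O(h^4wt^5\br\theta^{-3}).
\end{align*}
Since $\E\{U\cdot g(\theta)\mid A\}=0$, we obtain $D(\theta)=h^4D_0(\theta)+O(h^5\br\theta^{-3})$. This implies (\ref{tgoal}). \qed

\section{Proofs of Lemma \ref{energy} and Proposition \ref{third}}
\label{app:third}

\begin{proof}[Proof of Lemma \ref{energy}]
Condition (\ref{riskdiff}) implies $\E|g(\theta+Z)|^2\leq4\tr\Sigma$. We may thus integrate it against any integrable $w(\theta)\geq0$, obtaining
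\begin{equation}
\label{test}
\int|g(x)|^2\,\E\,w(x-Z)\,\dd x\leq2\int|g(x)|\,\left|\E\{Zw(x-Z)\}\right|\dd x<\infty .
\end{equation}
Define a probability measure $\tau$ by $\int A\,\dd\tau=\E\{|Z|^2\int_0^1A(sZ)\,\dd s\}/\tr\Sigma$. Using the geometric-series device of \citet{rubio84}, put
$$
w=\sum_{n\geq0}2^{-n}\,\tau^{*n}*w_0,\qquad w_0(x)=e^{-|x-x_0|/R}.
$$
Then $\int w=CR^p$, $\tau*w\leq2w$, and $\log w$ is $(1/R)$-Lipschitz. Hence $\E\,w(x-Z)\geq cw(x)$, while
$$
|\E\{Zw(x-Z)\}|=|\E[Z\{w(x-Z)-w(x)\}]|\leq R^{-1}(\tr\Sigma)(\tau*w)(x)\leq Cw(x)/R .
$$
Now (\ref{test}) and the Cauchy--Schwarz inequality give $\int|g|^2w\leq CR^{p-2}$. Finally, $w\geq e^{-1}$ on the ball in question.
\end{proof}

The same bounds show that the Bayes risk under the prior proportional to $w$ is $\tr\Sigma-O(R^{-2})$. This verifies the familiar fact, used in (\ref{riskdiff}), that the minimax risk is $\tr\Sigma$.

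\begin{proof}[Proof of Proposition \ref{third}]
Suppose that a Bayes rule $X+g(X)$ for a probability measure $\pi$ is minimax. Then $g(x)=-\E(Z\mid X=x)$ for almost every $x$ at which the marginal density $m$ is positive. Write $x=(y,v)$ and $\theta=(\theta',\theta'')$ in $\R^2\times\R^{p-2}$, and let $\mu=\E W$. With $\phi$ the density of $G$, and $w=v-\theta''+\mu$, we have
$$
m(x)=\int\phi(y-\theta')q(w)\,\pi(\dd\theta),\qquad \{\mu_1-g_3(x)\}m(x)=\int\phi(y-\theta')\,w_1q(w)\,\pi(\dd\theta).
$$
The last integrand is nonnegative, so we may restrict it to a fixed ball of positive prior mass. Let $K=[2R,3R]^{p-2}$, and let $\mathcal D_s$ be the disc $|y|\leq s$. For large $R$, (\ref{tail}) shows that $m>0$ on $\R^2\times K$ and that
$$
(\mu_1+|g|)\,m\geq cR^{-p}\exp\{(\log R)^{2/3}\}\quad\mbox{almost everywhere on }\mathcal D_1\times K .
$$
This set has volume $cR^{p-2}$, so the average of $|g|^2$ over it is bounded, by Lemma \ref{energy}. Taking logarithms and averaging,
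\begin{equation}
\label{lower}
\ave_{\mathcal D_1\times K}\log m\geq-p\log R+(\log R)^{2/3}-C .
\end{equation}
On the other hand $\int m=1$, so Jensen's inequality gives
\begin{equation}
\label{upper}
\ave_{\mathcal D_R\times K}\log m\leq-p\log R+C .
\end{equation}

For almost every $v\in K$, the function $m(\cdot,v)$ is the convolution of $\phi$ with a finite nonzero measure. Thus $u=\log m(\cdot,v)$ is smooth, and $\nabla u=(g_1,g_2)$ almost everywhere. Since $|\frac{\dd}{\dd s}\ave_{\mathcal D_s}u|\leq\ave_{\mathcal D_s}|\nabla u|$, integration over $1\leq s\leq R$ yields
$$
\left|\ave_{\mathcal D_1}u-\ave_{\mathcal D_R}u\right|\leq C\int_{\mathcal D_R}\frac{|\nabla u|}{\max(1,|y|)}\,\dd y\leq C\sqrt{\log R}\left(\int_{\mathcal D_R}|g|^2\,\dd y\right)^{1/2}.
$$
Average over $v\in K$ and use Lemma \ref{energy} again. The left sides of (\ref{lower}) and (\ref{upper}) then differ by at most $C\sqrt{\log R}$. This is a contradiction for large $R$.
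\end{proof}

\section{Proof of Proposition \ref{four}}
\label{app:four}

Existence for $p\geq5$ follows from Proposition \ref{student}(a) with $\alpha$ small. Now let $p\leq4$, and suppose that a Bayes rule $X+g(X)$ for a probability measure $\pi$ is minimax. We may assume $\E V=1$ and $\varepsilon\leq1$. Boundedness of the error density means that $\E V^{-p/2}<\infty$. Let $B_R$ be the ball of radius $R$ about the origin, and let $\omega$ be the area of the unit sphere.

Following \citet{berger75}, we pair the error density $f=\E\phi_V$ with the probability density $f_*=\E(V\phi_V)$, which satisfies $\nabla f_*(z)=-zf(z)$. Both are bounded, positive and radially decreasing. The ratio $f_*(z)/f(z)=\E(V\mid Z=z)$ is positive at zero and nondecreasing in $|z|$, by monotone likelihood ratio. Hence $f\leq Cf_*$ everywhere. Since both densities integrate to one, there is also an $r_0$ such that $f\leq f_*$ for $|z|\geq r_0$.

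Put $m=f*\pi$, $M=f_**\pi$ and $u=\log M$. Then $M$ is a positive, continuously differentiable probability density, and almost everywhere
\begin{equation}
\label{gradM}
g=\frac{\nabla M}{m},\qquad |\nabla u|=|g|\,\frac mM,\qquad \frac mM\leq C .
\end{equation}
We bound $g$ with the sharp constant, then show that $m/M$ is rarely much above one, and conclude that $M$ cannot be integrable.

\paragraph{A sharp bound on $g$.} We claim that, for $R\geq2$,
\begin{equation}
\label{sharp}
I_1:=\int_{1\leq|x|\leq R}|g|\,|x|^{1-p}\,\dd x\leq\omega p\log R+C .
\end{equation}
For $p=1$, Lemma \ref{energy} forces $g=0$ almost everywhere. For $p=2$ it gives $\int|g|^2<\infty$, and hence $I_1\leq C\sqrt{\log R}$.

For $p=3,4$, let $I_2=\int_{1\leq|x|\leq R}|g|^2|x|^{2-p}\,\dd x$. By Lemma \ref{energy}, each dyadic shell contributes $O(1)$ to $I_1$ and to $I_2$, and the same is true with any other center in place of the origin. Take $w(\theta)=\{\max(|\theta|,1)^{2-p}-R^{2-p}\}_+$ in (\ref{test}), which becomes
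\begin{equation}
\label{test2}
\int|g|^2\,(f*w)\leq2\int|g|\,(f_**|\nabla w|).
\end{equation}
Fix $z$ and put $a=2+2|z|$. In the range $a\leq|x|\leq R/2$,
\begin{align*}
w(x-z)&\geq|x|^{2-p}\{1-Ca/|x|-(|x|/R)^{p-2}\},\\
|\nabla w(x-z)|&\leq(p-2)|x|^{1-p}(1+Ca/|x|).
\end{align*}
The relative errors have a bounded sum over dyadic shells. Outside this range, $I_2$ involves $O(\log a)$ shells about the origin, and the support of $\nabla w(\cdot-z)$ meets $O(\log a)$ shells about $z$. Therefore
$$
\int|g|^2w(\cdot-z)\geq I_2-C\log a,\qquad \int|g|\,|\nabla w(\cdot-z)|\leq(p-2)I_1+C\log a .
$$
Both $f$ and $f_*$ have a logarithmic moment, so (\ref{test2}) gives $I_2\leq2(p-2)I_1+C$. Combining this with $I_1^2\leq I_2\,\omega\log R$ yields $I_1\leq2(p-2)\omega\log R+C$. As $2(p-2)\leq p$, (\ref{sharp}) follows.

\paragraph{A local comparison of $m$ and $M$.} We next show that there is an $\eta>0$ such that, for large $\ell$ and any $x_0$,
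\begin{equation}
\label{flat}
\int_{x_0+B_{9\ell}}|\nabla u|^2\leq\ell^{-2}\quad\Longrightarrow\quad\int_{x_0+B_\ell}(m/M-1)_+\leq C\ell^{p-\eta}.
\end{equation}
Take $x_0=0$. The average of $u$ over $x+B_1$ has gradient $O(1/\ell)$ for $x\in B_{8\ell}$. Multiplying $\pi$ by a constant does not affect (\ref{flat}), so we may assume these averages are $O(1)$. Each such ball $x+B_1$ then contains a point where $M\leq C$, and consequently has $\pi(x+B_1)\leq C$. By the Poincar\'e inequality on unit balls, $c\leq M\leq C$ on $B_{3\ell}$ outside an exceptional set of volume $O(1)$.

We first deal with distant prior mass. Choose a finite $(1/100)$-net $\{e_i\}$ of the unit sphere, and points $x_i$ within distance one of $7\ell e_i$ with $M(x_i)\leq C$. If $|\theta|>8\ell$, then $|\theta-x_i|\leq|\theta|-6\ell$ for some $i$. For $x\in B_{3\ell}$ and $r=|x-\theta|$, we thus have $r\geq5\ell$ and $|\theta-x_i|\leq r-2\ell$. Viewing $f$ as a function of the radius,
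$$
f_*(x_i-\theta)\geq\int_{r-2\ell}^rsf(s)\,\dd s\geq\ell\,rf(r)=\ell\,|\nabla f_*(x-\theta)| .
$$
It follows that
\begin{equation}
\label{far}
\int_{|\theta|>8\ell}|\nabla f_*(x-\theta)|\,\pi(\dd\theta)\leq\ell^{-1}\sum_iM(x_i)\leq C/\ell\quad\mbox{for }x\in B_{3\ell}.
\end{equation}

Let $\chi$ be a $(1/\ell)$-Lipschitz cutoff with values in $[0,1]$, equal to one on $B_{2\ell}$ and to zero outside $B_{3\ell}$. Put $\mu=\chi\pi$ and $M_0=f_**\mu$. The measure $\mu$ has bounded mass on unit cubes, and the suprema of $f_*$ and $|\nabla f_*|$ over the unit cubes of a lattice are summable. Thus $M_0$ and $\nabla M_0$ are bounded, and $\|M_0\|_2^2\leq C\ell^p$. Moreover
$$
\nabla M_0(x)-\chi(x)\nabla M(x)=\int\nabla f_*(x-\theta)\{\chi(\theta)-\chi(x)\}\,\pi(\dd\theta).
$$
The right side has $L^1$ norm $O(\ell^{p-1})$. For $|\theta|\leq8\ell$ this follows from the Lipschitz bound and $\int|z|^2f<\infty$, and for $|\theta|>8\ell$ it follows from (\ref{far}). Off the exceptional set $|\chi\nabla M|\leq C\chi|\nabla u|$, whose integral is $O(\ell^{p/2-1})$. On that set we use the boundedness of $\nabla M_0$. Altogether,
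$$
\|\nabla M_0\|_2^2\leq C\|\nabla M_0\|_1\leq C\ell^{p-1}.
$$

For $0<s<1$, write $f-f_*=\E\{(1-V)(\phi_V-f_*)\}=k+k'$, where $k$ and $k'$ are the contributions from $V\geq s$ and $V<s$. Then $\|k'\|_1\leq2\Pr(V<s)\leq Cs^{p/2}$. The Fourier transform of $f_*$ is $\hat f_*(\xi)=\E(Ve^{-V|\xi|^2/2})$, so $|\hat k|\leq4s^{-1}\hat f_*$. Also $|\hat k(\xi)|\leq C|\xi|^{2\varepsilon}$, because $1-e^{-y}\leq y^\varepsilon$ and $\E V^{1+\varepsilon}<\infty$. Use the first bound for $|\xi|>s$, and the second for $|\xi|\leq s$, where $\hat f_*\geq c$. This gives
$$
|\hat k(\xi)|\leq C(s^{2\varepsilon}+s^{-2}|\xi|)\,\hat f_*(\xi).
$$
By Plancherel's theorem, $\|k*\mu\|_2\leq Cs^{2\varepsilon}\|M_0\|_2+Cs^{-2}\|\nabla M_0\|_2$. Taking $s=\ell^{-1/8}$, we get
$$
\int_{B_\ell}|(f-f_*)*\mu|\leq C\ell^p\left(s^{2\varepsilon}+s^{-2}\ell^{-1/2}+s^{p/2}\right)\leq C\ell^{p-\eta}
$$
for some $\eta\in(0,1)$. If $\ell\geq r_0$, then $m-M\leq(f-f_*)*\mu$ on $B_\ell$, because $\pi-\mu$ is supported at distance at least $\ell$ from this ball. Since $M\geq c$ off the exceptional set, and $m/M\leq C$ on it, (\ref{flat}) follows.

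\paragraph{Conclusion.} For large $R$, take $\ell=R^{1/(p+2)}$ and cover $B_R$ by $O\{(R/\ell)^p\}$ balls of radius $\ell$ whose ninefold enlargements have bounded overlap. By (\ref{gradM}) and Lemma \ref{energy}, at most $C\ell^2R^{p-2}$ of them violate the hypothesis of (\ref{flat}). These have total volume $O(R^{p-1})$. As $m/M$ is bounded, there is an $\eta'>0$ with
$$
\int_{B_R}(m/M-1)_+^2\leq CR^{p-\eta'}.
$$
By Lemma \ref{energy} and the Cauchy--Schwarz inequality, a dyadic shell of radius $r$ contributes $O(r^{-\eta'/2})$ to $\int_{|x|\geq1}|g|\,(m/M-1)_+|x|^{1-p}\,\dd x$. This integral is therefore finite. Now (\ref{gradM}) and (\ref{sharp}) give
$$
\int_{1\leq|x|\leq R}|\nabla u|\,|x|^{1-p}\,\dd x\leq\omega p\log R+C .
$$
Hence the mean of $u=\log M$ over the sphere of radius $R$ is at least $-p\log R-C$. By Jensen's inequality the mean of $M$ there is at least $cR^{-p}$. This makes $\int M$ infinite, a contradiction. \qed

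\end{document}
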